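\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{\sc Theorem}
\newtheorem{prop}{\sc Proposition}
\newtheorem{lemm}{\sc Lemma}
\newtheorem{coro}{\sc Corollary}
\theoremstyle{definition}
\newtheorem{defi}{\sc Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title[Entropy and stable localization]{Positive entropy is the threshold for stable localization of H\"older potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider discrete Schr\"odinger operators whose potential is a H\"older function sampled along an ergodic volume preserving $C^2$ diffeomorphism. We prove that exponentially localized states occur for an open set of sampling functions if the entropy is positive, and only for a meagre set if it is zero. We also find the critical rate of decay. It is half the product of the H\"older exponent and the largest absolute value of a Lyapunov exponent of the diffeomorphism.
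\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an invertible map of a probability space $(M,\mu)$ that preserves $\mu$ and is ergodic. A function $f:M\to\R$ and a point $x\in M$ determine the operator on $\ell^2(\Z)$
\begin{equation}\tag{$*$}
(H_{f,x}\psi)(n)=\psi(n+1)+\psi(n-1)+f(T^nx)\psi(n).
\end{equation}

Fayad and Qu \cite{FQ} asked how random $T$ has to be for localization to occur, and they showed that mixing is not enough. We answer their question for smooth conservative systems and H\"older sampling functions, in the sense of Baire category. Here is an informal version of the answer. The precise one closes this section.

\medskip

\noindent{\bf Theorem.} {\it Over an ergodic volume preserving diffeomorphism, exponential localization can be stable under H\"older perturbations of the sampling function if and only if the entropy is positive.}

\medskip

We first review what is known on the random side. Bourgain and Schlag \cite{BS} proved localization on part of the spectrum for small potentials over hyperbolic automorphisms of the two-torus. Avila, Damanik and Zhang \cite{ADZ1,ADZ2} obtained complete localization for non-constant H\"older functions that are small or locally constant, over subshifts of finite type with a fixed point and a measure of bounded distortion. These results rest on uniform hyperbolicity and on a product structure of the measure. For non-uniformly hyperbolic measures with a product structure, Viana \cite{V} proved that typical H\"older cocycles have a non-zero exponent, which is not yet a spectral statement. A general system of positive entropy need not have a hyperbolic measure or a product structure, and need not be mixing.

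At zero entropy, localization does occur for special functions, such as large analytic ones over the skew-shift \cite{BGS}. The results that exclude it mostly come from Gordon's lemma, and so they need strong recurrence. Boshernitzan and Damanik \cite{BD} treat generic \emph{continuous} functions over systems with a repetition property. Fayad and Qu treat all H\"older functions, over a mixing system built to be super-recurrent. See also Avila \cite{A} for weakly mixing potentials with absolutely continuous spectrum.

Our approach uses neither recurrence nor mixing. It compares two rates: the decay of an eigenfunction and the separation of nearby orbits.

\medskip

We now fix the setting. Let $M$ be a closed Riemannian manifold with distance $d$. Let $T$ be a $C^2$ diffeomorphism of $M$ that preserves a probability measure $\mu$ with smooth positive density, and assume that $\mu$ is ergodic. We denote by $\lambda$ the largest absolute value of a Lyapunov exponent of $(T,\mu)$.

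Fix $0<a<1$. We write $[f]_a$ for the $a$-H\"older constant of $f$ and $\|f\|_a=\|f\|_\infty+[f]_a$. Let $\cC^a$ be the closure of the Lipschitz (equivalently, of the smooth) functions in this norm. This Banach space contains every $b$-H\"older function with $b>a$.

\begin{defi}
Let $\gamma>0$. A sequence $\psi$ is \emph{$\gamma$-localized} if $|\psi(n)|\le Ce^{-\gamma|n|}$ for some $C$ and all $n\in\Z$. A function $f$ \emph{has localized states} if, for a positive measure set of $x$, the operator $H_{f,x}$ has an eigenfunction that is $\gamma$-localized for some $\gamma>0$.
\end{defi}

\begin{theo}\label{main}
\leavevmode
\begin{itemize}
\item[(i)] For $f$ in a residual subset of $\cC^a$ and $\mu$-a.e.\ $x$, no eigenfunction of $H_{f,x}$ is $\gamma$-localized with $\gamma>a\lambda/2$.
\item[(ii)] Let $0<\gamma<a\lambda/2$. There are a non-empty open set $\mathcal U\subset\cC^a$ and a compact interval $J$ such that the following holds for every $f\in\mathcal U$ and $\mu$-a.e.\ $x$. The spectrum of $H_{f,x}$ meets the interior of $J$, it is pure point in $J$, and all eigenfunctions with eigenvalue in $J$ are $\gamma$-localized.
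\end{itemize}
\end{theo}

Pesin's formula \cite{Pe}, applied to $T$ and $T^{-1}$, gives $\lambda\le h_\mu(T)\le\lambda\dim M$. Hence we obtain the following.

\begin{coro}\label{cor}
If $h_\mu(T)=0$, the functions that have localized states form a meagre subset of $\cC^a$. If $h_\mu(T)>0$, they form a set with non-empty interior.
\end{coro}

On a surface $\lambda=h_\mu(T)$, so the critical inverse localization length is exactly $a\,h_\mu(T)/2$. Note that (i) involves no restriction on the size of $f$: a large coupling does not help a generic function. Note also that, by (ii), the theorem of \cite{FQ} has no analogue with positive entropy.

\begin{rem}
Part (i) does not exclude eigenfunctions with slower decay. In particular we do not claim that the generic spectrum is purely continuous at zero entropy. The rate $\gamma=a\lambda/2$ is also left undecided.
\end{rem}

Here is the idea of the proof. The eigenvalue of a $\gamma$-localized state feels the potential at time $n$ with weight $e^{-2\gamma|n|}$. If $2\gamma>a\lambda$, the eigenvalue is therefore more than $a$-H\"older as a function of $x$. A small change of $f$ can then cancel its variation and push it onto a fixed countable set. But a fixed energy is almost surely not an eigenvalue. If $2\gamma<a\lambda$, the dependence on the distant future is too rough to be cancelled in this way. It then plays the role of the independence in Anderson's model.

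The inequality $2\gamma<a\lambda$ is a form of the fiber bunching condition of \cite{BGV}. Examples in \cite{BV,Bu} show that Lyapunov exponents of H\"older cocycles can be discontinuous when bunching fails, and (i) is a spectral counterpart of that phenomenon. The Baire scheme in Section \ref{slow} is in the tradition of \cite{Si}. In Section \ref{fast}, the use of non-determinism is in the spirit of Kotani \cite{K} and Ledrappier \cite{L}, and the passage from large deviations to localization adapts the schemes of \cite{BS,JZ}.

\section{Slow separation and absence of localized states}\label{slow}

Part (i) comes from a criterion that compares eigenfunctions with an arbitrary rate of separation. Let $w:\Z\to[1,\infty)$ be such that $w(n+1)/w(n)$ is bounded above and away from zero. Let $a<b\le1$, and put
$$
K(x)=\sup_{n\in\Z,\ y\ne x}\frac{d(T^nx,T^ny)^b}{w(n)\,d(x,y)^b}.
$$

\begin{prop}[Delocalization criterion]\label{deloc}
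Assume that $K<\infty$ almost everywhere. Then for $f$ in a residual subset of $\cC^a$ and $\mu$-a.e.\ $x$, the operator $H_{f,x}$ has no eigenfunction with $\sum_nw(n)\psi(n)^2<\infty$.
\end{prop}

Eigenfunctions are taken real throughout.

\begin{proof}
\emph{Step 1: reduction to a countable family of closed sets.} Consider the following data:
\begin{itemize}
\item integers $k,N\ge1$;
\item a rational sequence $u$ supported in $[-N,N]$, with $u(0)=1$;
\item a compact set $B\subset\{K\le k\}$ that is disjoint from $Z=\bigcup_{0<|n|\le N}T^nB$.
\end{itemize}
Put $\eps=1/(100k)$ and
\begin{align*}
\cK&=\Big\{\psi:\ \sum_nw(n)(\psi(n)-u(n))^2\le\eps^2\Big\},\\
\Omega_f&=\{x\in B:\ H_{f,x}\text{ has an eigenfunction in }\cK\}.
\end{align*}
The set $\{K\le k\}$ is closed. We only use sets $B$ that are its intersections with closed balls from a fixed countable basis, so there are countably many data.

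Almost every $x$ is aperiodic and has $K(x),K(Tx)<\infty$. Suppose that such an $x$ has an eigenfunction with $\sum w\psi^2<\infty$. Then $x$ or $Tx$ has one with $\psi(0)=1$, and so it belongs to $\Omega_f$ for some data. It is therefore enough to fix the data and $\theta\in(0,1)$, and to prove that $\{f:\mu(\Omega_f)<2\theta\}$ is open and dense in $\cC^a$.

The set $\cK$ is compact for pointwise convergence and does not contain $0$. So $\{(f,x):x\in\Omega_f\}$ is closed in $C(M)\times B$. Hence any neighborhood of $\Omega_f$ contains $\Omega_{f+g}$ when $\|g\|_\infty$ is small, and
\begin{equation}\label{usc}
\mu(\Omega_{f+g}\setminus\Omega_f)\to0\quad\text{as }\|g\|_\infty\to0.
\end{equation}
This proves openness. To prove density, we fix a Lipschitz function $f$.

\smallskip
\emph{Step 2: regularity of the eigenvalue.} Let $\sigma=\sum u(n)^2\ge1$. For $\psi,\phi\in\cK$, both $\psi(0)\phi(0)$ and $\langle\psi,\phi\rangle/\sigma$ are within $0.021$ of $1$. Consequently
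\begin{equation}\label{overlap}
0<\frac{\sigma}{\langle\psi,\phi\rangle}\le1.03,\qquad
\Big|1-\frac{\sigma\psi(0)\phi(0)}{\langle\psi,\phi\rangle}\Big|\le0.05,\qquad
\sum_{|n|>N}w|\psi\phi|\le\eps^2.
\end{equation}
If $H_{f_1,x}\psi=E\psi$ and $H_{f_2,y}\phi=E'\phi$, then
\begin{equation}\label{green}
(E-E')\langle\psi,\phi\rangle=\sum_n\big(f_1(T^nx)-f_2(T^ny)\big)\psi(n)\phi(n).
\end{equation}
In particular, for any continuous $f_1$ and $x\in\Omega_{f_1}$, only one eigenvalue of $H_{f_1,x}$ has an eigenfunction in $\cK$. We call it $E_{f_1}(x)$.

Since $B\subset\{K\le k\}$, there is a constant $C_1$ such that for $x,y\in B$ and $\psi,\phi\in\cK$,
\begin{equation}\label{fpart}
1.03\sum_n|f(T^nx)-f(T^ny)|\,|\psi(n)\phi(n)|\le C_1d(x,y)^b.
\end{equation}
Thus $\sigma|E_f(x)-E_f(y)|\le C_1d(x,y)^b$ on $\Omega_f$.

\smallskip
\emph{Step 3: the target.} Let $s>0$ be small. By averaging over $s_0\in[0,s)$, we find $s_0$ such that the set
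$$
Y=\{x\in\Omega_f:\ \mathrm{dist}(E_f(x),s_0+s\Z)\le(1-\theta)s/2\}
$$
satisfies $\mu(\Omega_f\setminus Y)\le\theta$. If $Y$ is empty we are done. For $x\in Y$, let $t(x)$ be the point of $s_0+s\Z$ nearest to $E_f(x)$. If $|t(x)-t(y)|=js$ with $j\ge1$, then $|E_f(x)-E_f(y)|\ge\theta js$. So
\begin{equation}\label{target}
\sigma|t(x)-t(y)|\le\theta^{-1}C_1d(x,y)^b\qquad(x,y\in Y).
\end{equation}

\smallskip
\emph{Step 4: moving the eigenvalue to the target.} Put $R=2(1+\theta^{-1})C_1+1$, which does not depend on $s$. Let
\begin{align*}
\cG&=\{g:\ g|_Z=0,\ \|g\|_\infty\le\sigma s,\ [g]_b\le R\},\\
\cS&=\{(g,x)\in\cG\times Y:\ x\in\Omega_{f+g}\}.
\end{align*}
The space $\cG$ is complete for the uniform distance. On $\cS$ we define
$$
F(g,x)=g(x)+\sigma\big(t(x)-E_{f+g}(x)\big).
$$
Take $(g,x)$ and $(g',y)$ in $\cS$, and apply \eqref{green} to $f+g$ and $f+g'$. The functions $g$ and $g'$ contribute nothing for $0<|n|\le N$. Their contribution at $n=0$ almost cancels $g(x)-g'(y)$, by \eqref{overlap}. For $|n|>N$ we use
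$$
|g(T^nx)-g'(T^ny)|\le\|g-g'\|_\infty+kRw(n)d(x,y)^b.
$$
With \eqref{fpart} and \eqref{target}, this gives
\begin{align}
|F(g,x)-F(g',y)|&\le(1+\theta^{-1})C_1d(x,y)^b\notag\\
&\qquad+(0.05+1.03k\eps^2)\big(\|g-g'\|_\infty+Rd(x,y)^b\big)\notag\\
&\le0.1\|g-g'\|_\infty+Rd(x,y)^b.\label{joint}
\end{align}
For $x\in Y$ we have $(0,x)\in\cS$ and $|F(0,x)|\le\sigma s/2$. So \eqref{joint} also gives $|F|\le\sigma s$ on $\cS$.

We extend $F$ to $\cG\times M$ by McShane's formula,
$$
\widehat F(g,x)=\inf_{(g',y)\in\cS}\big\{F(g',y)+0.1\|g-g'\|_\infty+Rd(x,y)^b\big\}.
$$
The extension still satisfies \eqref{joint}. Let $m(x)=\min(\sigma s,R\,\mathrm{dist}(x,Z)^b)$. For small $s$ we have $m=\sigma s$ on $B$. The truncation
$$
\Phi(g)=\max\big(-m,\min(m,\widehat F(g,\cdot))\big)
$$
is then a contraction of $\cG$ into itself, and $\Phi(g)(x)=F(g,x)$ for $(g,x)\in\cS$. Its fixed point $g$ satisfies
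$$
E_{f+g}(x)=t(x)\in s_0+s\Z\qquad\text{for every }x\in Y\cap\Omega_{f+g}.
$$

A fixed energy is almost surely not an eigenvalue \cite{Pa}. (The eigenprojection has trace at most one, and its diagonal entries all have the same expectation.) Therefore $\mu(Y\cap\Omega_{f+g})=0$, and \eqref{usc} gives $\mu(\Omega_{f+g})<2\theta$ for small $s$. Finally $g$ is $b$-H\"older, so $g\in\cC^a$, and
$$
\|g\|_a\le\sigma s+(2\sigma s)^{1-a/b}R^{a/b}\to0\quad\text{as }s\to0.
$$
This proves density.
\end{proof}

To apply the criterion we need a standard estimate.

\begin{lemm}\label{sep}
For every $\eta>0$ and a.e.\ $x$, there is $C$ such that $d(T^nx,T^ny)\le Ce^{(\lambda+\eta)|n|}d(x,y)$ for all $y\in M$ and $n\in\Z$.
\end{lemm}

\begin{proof}
By symmetry we take $n\ge0$. The functions $h_m=\frac1m\log^+\|DT^m\|$ converge in $L^1$ to a constant that is at most $\lambda$. So do their Birkhoff limits under $T^m$. Hence for a.e.\ $x$ there is $m$ such that the increasing sequence
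$$
\Pi_j=\prod_{0\le i<j}e^{m(h_m(T^{im}x)+\eta/4)}
$$
is $O(e^{(\lambda+\eta)jm})$. Choose $\delta>0$ such that $d(T^mp,T^mq)\le e^{m(h_m(p)+\eta/4)}d(p,q)$ whenever $d(p,q)\le\delta$. If $\Pi_jd(x,y)\le\delta$, induction gives $d(T^{jm}x,T^{jm}y)\le\Pi_jd(x,y)$. Otherwise this distance is at most $\delta^{-1}\mathrm{diam}(M)\,\Pi_jd(x,y)$. The intermediate times cost only a constant factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i)]
Let $\gamma'>a\lambda/2$ be rational. Choose $b\in(a,1)$ and $\eta>0$ with $b(\lambda+\eta)\le2\gamma'$. By Lemma \ref{sep}, Proposition \ref{deloc} applies with $w(n)=e^{2\gamma'|n|}$. It excludes $\gamma$-localized eigenfunctions for all $\gamma>\gamma'$. We then intersect the residual sets over $\gamma'$.
\end{proof}

\begin{rem}
Slower separation gives a stronger conclusion. For the time one map of a horocycle flow on a compact quotient, which is mixing, we may take $w(n)=1+n^2$. For generic $f\in\cC^a$, there is then almost surely no eigenfunction with a finite second moment.
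\end{rem}

\section{Fast separation and stable localization}\label{fast}

We now prove (ii). After some reminders, we give a criterion for localization. We then define the open set $\mathcal U$ and check that its elements meet the criterion.

\subsection{The past of an orbit}

Replacing $T$ by $T^{-1}$ reflects the potential. So we may assume that $\lambda>0$ is the top exponent of $T$. Fix $\chi<\lambda$ with $\gamma<a\chi/2$.

By \cite[Lemma 9.1.1]{LY}, there is an increasing and generating measurable partition $\xi$ subordinate to the strong unstable manifolds of exponent $\lambda$. Let $\cF_t$ be the $\sigma$-algebra of $T^{-t}\xi$. We use the following standard properties, valid after a null set is discarded.
\begin{itemize}
\item[(P1)] The $\sigma$-algebras $\cF_t$ increase to the full $\sigma$-algebra as $t\to\infty$.
\item[(P2)] There is a finite $\cF_0$-measurable function $P$ such that $d(T^{-j}x,T^{-j}y)\le P(x)e^{-\chi j}$ for all $j\ge0$ and all $x,y$ in the same atom of $\xi$.
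\item[(P3)] $\cF_0$ is not the full $\sigma$-algebra.
\end{itemize}
Property (P2) holds because each atom lies in a forward image of a local strong unstable disc. Property (P3) holds because volume has absolutely continuous conditional measures on strong unstable manifolds; see \cite{Pe,BP}. From (P1) and (P2), if $x$ and $y$ are in the same atom of $\cF_t$, then
\begin{equation}\label{past}
d(T^kx,T^ky)\le P(T^sx)e^{-\chi(s-k)}\qquad\text{for }k\le s\le t.
\end{equation}

\subsection{Transfer matrices and typical orbits}

For a solution of $H_{f,x}\psi=E\psi$, put $z_k=(\psi(k),\psi(k-1))$. For a box $I=[i,j)\subset\Z$, the transfer matrix $A_I(x,E)\in\mathrm{SL}(2,\R)$ sends $z_i$ to $z_j$. We write $A_n=A_{[0,n)}$ and use the Hilbert--Schmidt norm.

By \emph{typical sets} we mean sets of the form
$$
\cT_n=\Big\{x:\ \sum_{0\le k<n}v_i(T^kx)\le c_in\ \text{ for all }i\Big\},
$$
where the $v_i$ are finitely many integrable functions with $\int v_i\,d\mu<c_i$. By Birkhoff's theorem, for a.e.\ $x$ and every $D$, we have $T^tx\in\cT_n$ for all $|t|\le Dn$ once $n$ is large.

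\subsection{Localization criterion}

The criterion needs a large deviation bound in the forward direction only, and only along typical orbits. This is why no rate of mixing is required.

\begin{prop}[Localization criterion]\label{loc}
Let $f\in\cC^a$, let $J$ be a compact interval of positive length, and let $\kappa>0$ and $0<\eps<1/10$. Assume the following.
\begin{itemize}
\item[(a)] $\|A_n(x,E)\|\le Ce^{(1+\eps)\kappa n}$ for all $x\in M$, $E\in J$ and $n\ge1$.
\item[(b)] There are typical sets $\cT_n$ and $c>0$ such that, for all large $n$ and every $\cF_0$-measurable function $E:M\to J$,
$$
\mu\{x\in\cT_n:\ \|A_n(x,E(x))\|\le3e^{(1-\eps)\kappa n}\}\le e^{-cn}.
$$
\end{itemize}
Then for a.e.\ $x$ the spectrum of $H_{f,x}$ is pure point in $J$, and all eigenfunctions with eigenvalue in $J$ are $(1-5\eps)\kappa$-localized.
\end{prop}

\begin{proof}
Put $\vartheta_I=e^{(1-\eps)\kappa|I|}$. We call $I$ \emph{bad} at $E$ if $\|A_I(x,E)\|\le\vartheta_I$, and \emph{good} otherwise. Let $\Gamma\ge2$ bound the one-step matrices for energies in $J$ and potential values in $[-\|f\|_\infty,\|f\|_\infty]$. A change of at most $\eta$ in the energy or in the potential, within these ranges, changes $A_I$ by at most
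\begin{equation}\label{lip}
|I|\,\Gamma^{|I|}\eta.
\end{equation}
Fix integers $K,K'$ with $cK>2\log\Gamma$ and $a\chi K'>2K\log\Gamma$. Let $D$ be a large integer.

\smallskip
\emph{Step 1: no double resonances.} Call $(I,I')$ an $\ell$-pair if both boxes lie in $[-D\ell,D\ell]$, their lengths are $|I|=2K\ell$ and $|I'|=2\ell$, and $I'$ lies at least $2K'\ell$ to the right of $I$. We claim that for a.e.\ $x$ and all large $\ell$, the two boxes of an $\ell$-pair are never bad at the same $E\in J$.

Let $i$ and $t$ be the left ends of $I$ and $I'$. Let $\widetilde A(x,E)$ be the transfer matrix over $I$ of the potential $\E[f\circ T^k|\cF_t]$. The equation $\|\widetilde A(x,E)\|^2=4\vartheta_I^2$ is polynomial in $E$, of degree $4K\ell$. We list its roots in $J$ as $\cF_t$-measurable functions $E_1(x),\dots,E_{4K\ell}(x)$, and pad the list with an endpoint of $J$.

We use (b) twice. First take constant energies, and apply Fubini's theorem and Markov's inequality. Outside a set of measure $|J|e^{-cK\ell}$, the condition $T^ix\in\cT_{2K\ell}$ implies
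\begin{equation}\label{thin}
\mathrm{Leb}\{E\in J:\ \|A_I(x,E)\|\le3\vartheta_I\}\le e^{-cK\ell}.
\end{equation}
Next take the energies $E_j\circ T^{-t}$. Outside a set of measure $4K\ell e^{-2c\ell}$, the condition $T^tx\in\cT_{2\ell}$ implies
\begin{equation}\label{goodright}
\|A_{I'}(x,E_j(x))\|>3\vartheta_{I'}\quad\text{for all }j.
\end{equation}
There are $O(\ell^2)$ pairs. By the Borel--Cantelli lemma, for a.e.\ $x$ and large $\ell$, both \eqref{thin} and \eqref{goodright} hold for every $\ell$-pair.

Choose $P_0$ with $\mu\{P\le P_0\}>0$. By Birkhoff's theorem, for a.e.\ $x$ and large $\ell$, the gap of every $\ell$-pair contains a time $s$ that is at distance at least $K'\ell$ from $I$ and has $P(T^sx)\le P_0$. By \eqref{past}, the two potentials on $I$ then differ by at most $[f]_aP_0^ae^{-a\chi K'\ell}$. By \eqref{lip}, $\|\widetilde A-A_I\|\le1$ on $J$ for large $\ell$.

Suppose that $I$ is bad at $E$. Then $\|\widetilde A(x,E)\|<2\vartheta_I$. By \eqref{thin}, we have $\|\widetilde A\|>2\vartheta_I$ at some point of $J$ within $2e^{-cK\ell}$ of $E$. So $|E-E_j(x)|\le2e^{-cK\ell}$ for some $j$. Now \eqref{lip} and \eqref{goodright} show that $I'$ is good at $E$. This proves the claim.

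\smallskip
\emph{Step 2: the effect of a good box.} If $[k-r,k+r)$ is good at $E$ and $r$ is large, then every solution satisfies
\begin{equation}\label{step}
\|z_k\|\le e^{-(1-4\eps)\kappa r}\max(\|z_{k-r}\|,\|z_{k+r}\|).
\end{equation}
Indeed, let $A_-=A_{[k-r,k)}$ and $A_+=A_{[k,k+r)}$. Choose unit vectors $v,v'$ with $|\det(A_+A_-v,v')|\ge\|A_+A_-\|/2$, and put $y=A_-v$ and $y'=A_+^{-1}v'$. Then
$$
\det(y,y')\,z_k=\det(z_k,y')\,y-\det(z_k,y)\,y'.
$$
Here $|\det(y,y')|\ge\frac12e^{2(1-\eps)\kappa r}$, while $|\det(z_k,y)|\le\|z_{k-r}\|$ and $|\det(z_k,y')|\le\|z_{k+r}\|$. The norms of $y$ and $y'$ are bounded by (a), and \eqref{step} follows.

\smallskip
\emph{Step 3: decay.} Fix $x$ as in Step 1. Let $\psi\ne0$ be a polynomially bounded solution with $E\in J$. Since $z_0\neq0$, \eqref{step} shows that $[-r,r)$ is bad for all large $r$. Put $K_1=K+1+2K'$ and apply Step 1 twice, for large $\ell$.
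\begin{itemize}
\item With $I=[-K\ell,K\ell)$, all boxes of radius $\ell$ centered in $[K_1\ell,(D-K)\ell]$ are good.
\item With $I'=[-\ell,\ell)$, all boxes of radius $K\ell$ centered in $[-(D-K)\ell,-K_1\ell]$ are good.
\end{itemize}
Given $k$ with $|k|$ large, take $\ell=\lfloor2|k|/D\rfloor$. Starting at $k$, we can iterate \eqref{step} at least $(D/2-K_1)\ell/r$ times, where $r=\ell$ if $k>0$ and $r=K\ell$ if $k<0$. So for some $C$,
$$
\|z_k\|\le|k|^C\exp\big(-(1-4\eps)(1-2K_1/D)\kappa|k|\big).
$$
If $D$ was chosen large enough, $\psi$ is $(1-5\eps)\kappa$-localized. The spectral measures are carried by the energies that have a polynomially bounded solution \cite{CL}. So the spectrum in $J$ is pure point.
\end{proof}

\subsection{Choice of the sampling function}\label{choice}

Our functions consist of a weak background, which supplies the randomness, and rare wells, which supply spectrum above the free band.

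By (P3), there is a Lipschitz function $f_0$ with $\|f_0\|_\infty\le1$ that is not $\cF_0$-measurable. For $0<\kappa<a\chi/2$, put
$$
\varphi_\kappa=\sum_{j\in\Z}e^{-2\kappa j}\big(f_0\circ T^j-\E[f_0\circ T^j|\cF_0]\big).
$$
By (P2), for a.e.\ $x$ this is a Laurent series in $\zeta=e^{-2\kappa}$ that converges for $e^{-a\chi}<|\zeta|<1$. Its constant term is non-zero on a set of positive measure. So it cannot vanish a.e.\ for all rational $\kappa$ in an interval. We fix
$$
\kappa\in(\gamma,a\chi/2)\quad\text{such that }\varphi_\kappa\text{ does not vanish a.e.}
$$

On almost every atom of $\xi$, the function $\varphi_\kappa$ is bounded and has conditional mean zero. It is therefore non-constant on a positive measure set of atoms. Hence there are a set $G\in\cF_0$ of positive measure and constants $P_0,\delta,c_0>0$ with the following properties. We have $P\le P_0$ on $G$, and on each atom in $G$ the conditional measure $\mu_x$ satisfies
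\begin{equation}\label{nondet}
\mu_x\{|\varphi_\kappa-s|\le2\delta\}\le1-c_0\qquad\text{for all }s\in\R.
\end{equation}
Let $\varphi=1_G\varphi_\kappa$. It is bounded, and for $x,y$ in the same atom in $G$,
\begin{equation}\label{diff}
\varphi(x)-\varphi(y)=\sum_{j\in\Z}e^{-2\kappa j}\big(f_0(T^jx)-f_0(T^jy)\big).
\end{equation}

Fix $0<\eps<1/10$ such that $(1-5\eps)\kappa\ge\gamma$ and
$$
\nu:=\min\big(\kappa,\ a\chi-2(1+\eps)\kappa\big)>0.
$$
Fix an aperiodic point $x_0$. For $\beta,\rho>0$ and $0<\tau\le\beta$, define
\begin{gather*}
W(x)=2\sinh\kappa\cdot\max\big(0,1-d(x,x_0)/\rho\big),\qquad E_0=2\cosh\kappa,\\
\mathcal U=\{\beta f_0+W+g:\ g\in\cC^a,\ \|g\|_a<\tau\},\qquad J=[E_0-5\beta,E_0+5\beta].
\end{gather*}

\begin{prop}\label{check}
Choose $\beta$ small, then $\rho$ small, then $\tau$ small. Then for every $f\in\mathcal U$:
\begin{enumerate}
\item the spectrum of $H_{f,x}$ meets the interior of $J$ for a.e.\ $x$;
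\item condition (a) of Proposition \ref{loc} holds;
\item condition (b) of Proposition \ref{loc} holds.
\end{enumerate}
\end{prop}

Propositions \ref{loc} and \ref{check} together give Theorem \ref{main} (ii). Only Proposition \ref{check} is left to prove.

\subsection{Proof of Proposition \ref{check}}

We say that $k$ is a \emph{well time} for $x$ if $d(T^kx,x_0)<\rho$. Since $x_0$ is aperiodic, distinct well times differ by at least some $n_\rho$, with $n_\rho\to\infty$ as $\rho\to0$.

\smallskip
\noindent{\sl Proof of Property (1).} The sequence $u(n)=e^{-\kappa|n|}$ is an eigenfunction with eigenvalue $E_0$ for the potential that equals $2\sinh\kappa$ at $0$ and vanishes elsewhere. Let $x$ be in the positive measure set $\{W\ge2\sinh\kappa-\beta\}$. For small $\rho$,
$$
\|(H_{f,x}-E_0)u\|\le3\beta\|u\|+2\sinh\kappa\,\|u1_{|n|\ge n_\rho}\|\le4\beta\|u\|.
$$
Since the spectrum is almost surely constant, (1) follows.

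\smallskip
\noindent{\sl Proof of Property (2).} For a solution $\psi\ne0$ with $E\in J$, put
$$
p_k=\psi(k)-e^{-\kappa}\psi(k-1),\quad q_k=e^{\kappa}\psi(k-1)-\psi(k),\quad N_k=\max(|p_k|,|q_k|).
$$
Then $N_k$ is comparable to $\|z_k\|$. With $U_k=f(T^kx)-E+E_0$, the equation becomes
\begin{equation}\label{pq}
\begin{gathered}
p_{k+1}=e^\kappa p_k-U_k\psi(k),\qquad q_{k+1}=e^{-\kappa}q_k+U_k\psi(k),\\
\psi(k)=\frac{e^\kappa p_k+e^{-\kappa}q_k}{2\sinh\kappa}.
\end{gathered}
\end{equation}
We call the time $k$ \emph{rising} if $|p_k|\ge|q_k|$, and \emph{falling} otherwise. Put $\eps'=\eps/10$. If $k$ is not a well time, then $|U_k|\le7\beta$. So for small $\beta$, at every such $k$:
\begin{itemize}
\item[(R1)] $|\log(N_{k+1}/N_k)|\le(1+\eps')\kappa$;
\item[(R2)] if $k$ is rising, then $k+1$ is rising and $N_{k+1}\ge e^{(1-\eps')\kappa}N_k$;
\item[(R3)] if $k$ and $k+1$ are falling, then $N_{k+1}\le e^{-(1-\eps')\kappa}N_k$.
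\end{itemize}
At a well time, $|\log(N_{k+1}/N_k)|$ is bounded by a constant depending only on $\kappa$. Once $n_\rho$ is large, we get
\begin{equation}\label{upper}
N_j\le Ce^{(1+\eps)\kappa|j-k|}N_k\qquad\text{for all }j,k.
\end{equation}
This proves (2). Here and below, constants $C$ and $O(\cdot)$ do not depend on $\beta,\rho,\tau$.

\smallskip
\noindent{\sl Proof of Property (3).} Fix an $\cF_0$-measurable function $E:M\to J$. Let $\psi^x$ be the solution at energy $E(x)$ with $z_0=(1,0)$. Rising and falling times for $x$ now refer to $\psi^x$. Put
$$
m=\lceil2\nu^{-1}\log(1/\rho)\rceil.
$$
Let $S(x)$ be the set of $t\in[m,n-m)$ such that every $k\in[t-m,t+m]$ is falling and is not a well time.

The main point is that a solution can keep falling only if the future is finely tuned to the past.

\begin{lemm}\label{tuned}
Let $x,y$ be in the same atom of $\cF_t$, with $T^tx\in G$. If $t\in S(x)\cap S(y)$, then $|\varphi(T^tx)-\varphi(T^ty)|\le\delta$.
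\end{lemm}

\begin{proof}
Multiply each of $\psi^x$ and $\psi^y$ by a constant so that $q_t=2e^\kappa\sinh\kappa$. By (R3) and \eqref{upper}, both solutions satisfy
\begin{equation}\label{env}
\|z_{t+j}\|\le Ce^{-(1-\eps')\kappa j}\ \ (0\le j\le m),\qquad
\|z_{t+j}\|\le Ce^{(1+\eps)\kappa|j|}\ \ (j<0).
\end{equation}
Let $j_0<m$ be an integer, to be chosen below, and let $|j|\le j_0$. Solving \eqref{pq} for $q$ from time $t$ gives $q_{t+j}=e^{-\kappa j}q_t+O_{j_0}(\beta)$. Solving it for $p$ backwards from time $t+m$ gives
$$
p_{t+j}=e^{-\kappa(m-j)}p_{t+m}+\sum_{i=j}^{m-1}e^{-\kappa(i-j+1)}U_{t+i}\psi(t+i)=O_{j_0}(\beta+\rho),
$$
because $e^{-\kappa m}\le e^{-\nu m}\le\rho^2$. Hence both solutions satisfy
\begin{equation}\label{profile}
\psi(t+j)=e^{-\kappa j}+O_{j_0}(\beta+\rho)\qquad(|j|\le j_0).
\end{equation}

The two solutions have the same energy, and their Wronskian vanishes at time $0$. By \eqref{env}, it is $O(\rho)$ at time $t+m$. Summing its increments gives $\Sigma(f)=O(\rho)$, where
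$$
\Sigma(h)=\sum_{j=-t}^{m-1}\big(h(T^{t+j}x)-h(T^{t+j}y)\big)\psi^x(t+j)\psi^y(t+j).
$$
By \eqref{past} and \eqref{env}, the $j$-th term of $\Sigma(h)$ is at most $C\|h\|_ae^{-\nu|j|}$ in absolute value. This is where the inequality $2\kappa<a\chi$ is decisive.

It follows that $\Sigma(g)=O(\tau)$. The function $W$ contributes only for $j<-m$, so $\Sigma(W)=O(\rho^{-a}e^{-\nu m})=O(\rho)$. By \eqref{profile} and \eqref{diff},
$$
\Sigma(f_0)=\varphi(T^tx)-\varphi(T^ty)+O(e^{-\nu j_0})+O_{j_0}(\beta+\rho).
$$
Since $f=\beta f_0+W+g$, we conclude that
$$
|\varphi(T^tx)-\varphi(T^ty)|\le Ce^{-\nu j_0}+C_{j_0}(\beta+\rho)+C(\rho+\tau)/\beta.
$$
This is at most $\delta$ if we choose $j_0$, $\beta$, $\rho$ and $\tau$ in that order.
\end{proof}

We turn the lemma into a probability estimate in three steps.

\smallskip
\emph{Step 1: the typical sets.} By ergodicity, there is an integer $Q$ such that $G^*=\bigcup_{0\le j<Q}T^{-j}G$ has measure larger than $1-\eps'/4$. Put $\eta=c_0\eps'/(4Q)$. By (P1), there is $l\ge1$ such that $\tilde\varphi=\E[\varphi|\cF_l]$ satisfies $\int v\,d\mu<\eta$, where
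$$
v=\delta^{-1}\big(|\varphi-\tilde\varphi|+\E[\,|\varphi-\tilde\varphi|\,|\cF_0]\big).
$$
The numbers $Q,\eta,l$ do not depend on $\beta,\rho,\tau$. Put $\omega=2\mu\{d(\cdot,x_0)<\rho\}$. Then $m\omega\to0$ as $\rho\to0$. Let $\cT_n$ be the set of $x$ such that:
\begin{itemize}
\item $[0,n)$ contains at most $\omega n$ well times;
\item $[0,n)$ contains at most $\eps'n/4$ times $k$ with $T^kx\notin G^*$;
\item $\sum_{0\le k<n}v(T^kx)\le\eta n$.
\end{itemize}

\smallskip
\emph{Step 2: slow growth makes $S(x)$ large.} Let $x\in\cT_n$. The well times cut $[0,n)$ into at most $\omega n+1$ intervals. In each of them, the falling times form an initial segment, by (R2). So $S(x)$ is a union of at most $\omega n+1$ intervals. Moreover, at most $(2m+1)(\omega n+1)$ times in $[0,n)\setminus S(x)$ are falling or are well times. By (R1) and (R2),
$$
\log N_n\ge(1-\eps')\kappa n-2\kappa|S(x)|-Cm(\omega n+1).
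$$
Take $\rho$ small and $n$ large, and suppose that
\begin{equation}\label{bad}
x\in\cT_n\quad\text{and}\quad\|A_n(x,E(x))\|\le3e^{(1-\eps)\kappa n}.
\end{equation}
Then $|S(x)|>\eps'n$.

At most $Q(\omega n+1)\le\eps'n/4$ times $t\in S(x)$ have $[t,t+Q)\not\subset S(x)$. At most $\eps'n/4$ of them have $T^tx\notin G^*$. Each remaining $t$ is followed, in fewer than $Q$ steps, by a visit to $G$ at a time in $S(x)$. Therefore
\begin{equation}\label{many}
\#\{t\in S(x):\ T^tx\in G\}\ge\frac{\eps'n}{2Q}.
\end{equation}

\smallskip
\emph{Step 3: this is unlikely.} On each atom of $\cF_t$, let $s_t$ be the conditional essential infimum of $\varphi\circ T^t$ over the set $\{x:\ T^tx\in G,\ t\in S(x)\}$. Put $s_t=0$ if this set is conditionally null. Then $s_t$ is $\cF_t$-measurable. By Lemma \ref{tuned}, $|\varphi\circ T^t-s_t|\le\delta$ almost everywhere on that set.

Let $h:\R\to[0,1]$ be $\delta^{-1}$-Lipschitz, equal to $1$ on $[-\delta,\delta]$ and to $0$ outside $[-2\delta,2\delta]$. Define
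$$
X_t=h(\tilde\varphi\circ T^t-s_t),\qquad Z_t=(1_G\circ T^t)\big(X_t-\E[X_t|\cF_t]\big).
$$
Then $|Z_t|\le1$, the function $Z_t$ is $\cF_{t+l}$-measurable, and $\E[Z_t|\cF_t]=0$.

Suppose that $t\in S(x)$ and $T^tx\in G$. With $\varphi$ in place of $\tilde\varphi$, the value of $X_t$ would be $1$, and its conditional expectation would be at most $1-c_0$ by \eqref{nondet}. Hence $Z_t(x)\ge c_0-v(T^tx)$. By \eqref{many}, almost every $x$ that satisfies \eqref{bad} has
$$
\sum_{t\in S(x)}Z_t(x)\ge\frac{c_0\eps'n}{2Q}-\eta n=\eta n.
$$

Now let $S\subset[0,n)$ be a fixed set. Along each residue class modulo $l$, the $Z_t$ are martingale differences. For $n\ge l$, Azuma's inequality gives
$$
\mu\Big\{\sum_{t\in S}Z_t\ge\eta n\Big\}\le l\exp\Big(-\frac{\eta^2n}{4l}\Big).
$$
The number of unions of at most $\omega n+1$ intervals in $[0,n)$ is at most $\sum_{j\le2\omega n+2}\binom{n+1}{j}$. For small $\rho$ and large $n$, this is at most $\exp(\eta^2n/(8l))$. So for large $n$ the set defined by \eqref{bad} has measure at most $e^{-cn}$, with $c=\eta^2/(10l)$. None of the bounds depends on the function $E$. This proves Property (3), and completes the proof of Theorem \ref{main}. \hfill$\Box$

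\end{document}
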